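\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathbf G}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ff}{\mathcal F}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Mass Equidistribution in Norm for Automorphic Forms of Cohomological Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hecke eigenforms of cohomological type on a compact congruence quotient of $(\HH^3)^d$ have asymptotically constant pointwise length. As the weight grows, their mass densities converge to $1$ in $L^p$ for some $p>1$, and hence in total variation, whereas quantum unique ergodicity asserts only weak convergence. We assume neither the Ramanujan conjecture nor any relation between the weights at different places. The main step is a bound for the densities in a Besov space of positive order which is uniform in the weight. As an application, we show that the zeros of these forms equidistribute on almost every tangent sphere.
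\end{abstract}

\section{Introduction}
\label{intro}

Let $\Phi$ be an $L^2$ normalised automorphic form on a locally symmetric space. Quantum unique ergodicity (QUE), in the sense of Rudnick and Sarnak \cite{RS}, says that the measure $|\Phi|^2 dy$ approaches the uniform measure as $\Phi$ becomes more oscillatory. For Hecke eigenforms on $GL_2$ this is known in many cases. Lindenstrauss \cite{Li} and Soundararajan \cite{So} treated Maass forms over $\Q$, and Shem-Tov and Silberman \cite{SS} treated Maass forms over number fields. Holowinsky and Soundararajan \cite{HS} treated holomorphic forms on the modular surface. Their method was carried over to Hilbert modular forms by Marshall \cite{Ma} and Nelson \cite{Ne}.

In each of these theorems the convergence is weak, and for scalar forms one cannot ask for convergence in norm. Suppose, for instance, that the mass densities of holomorphic forms of weight $k$ tended to $1$ in $L^1$. On rescaling a typical disc of radius $k^{-1/2}$ we would find a holomorphic function $f$ with $|f(z)| = e^{|z|^2}$, and there is no such function.

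At a complex place, the counterpart of a holomorphic form is a harmonic $1$-form with values in the local system $\Sym^n \otimes \overline{\Sym}^n$. Marshall \cite{Ma} proved weak convergence of mass for such forms on $GL_2$ over a number field, assuming the Ramanujan conjecture and that all weights grow at comparable rates. For imaginary quadratic fields the Ramanujan hypothesis is now a theorem of Boxer, Calegari, Gee, Newton and Thorne \cite{BCGNT}. These forms have a growing number of components, so the obstruction above disappears. We show that on compact quotients the density itself converges. For $3$-manifolds the statement is as follows.

\begin{theorem}
\label{intro1}
Let $Y$ be a closed connected congruence hyperbolic $3$-manifold as in section \ref{manifolds}, with its volume normalised to be $1$. Let $\omega$ run through $L^2$ normalised harmonic Hecke $1$-forms on $Y$ with values in $\Sym^n \otimes \overline{\Sym}^n$. Then
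\begin{equation*}
\int_Y \left| \, \|\omega(y)\|^2 - 1 \right| dy \longrightarrow 0 \qquad \text{as } n \to \infty.
\end{equation*}
Moreover, there is $q_0 > 2$ such that $\|\omega\|_{L^q} \to 1$ for all $0 < q \le q_0$.
\end{theorem}

Thus the mass of a measurable set is $\vol(E) + o(1)$ uniformly over all $E \subset Y$, even if $E$ is chosen in terms of $\omega$. We prove the same on compact quotients of $(\HH^3)^d$ over any number field with $d \ge 1$ complex places. This includes fields where the Ramanujan conjecture is open, and only one of the weights needs to grow. A different strengthening of weak convergence, for forms of fixed weight and growing level pushed forward to level one, appears in \cite{Be}.

Rudnick \cite{Ru} and Marshall \cite{Ma} deduced the equidistribution of zeros of holomorphic forms from QUE. At a complex place the value of the form at $y$ is a binary form, whose roots are points of the unit tangent sphere at $y$. The form is holomorphic only along these spheres, so one needs to know the distribution of mass on individual spheres, which weak convergence does not give. Our results do give it, and we deduce that the roots equidistribute on almost every sphere.

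Our results have three limitations. They do not cover quotients with cusps, such as the Bianchi manifolds of \cite{Ma}, for a reason given in section \ref{outline}. They require the quaternion algebra to be ramified at the real places. Finally, although our regularity estimate saves a power, the limit is identified by measure rigidity, so we obtain no rate in theorem \ref{intro1}.

\subsection{Structure of the Paper}

Section \ref{notation} fixes notation, section \ref{results} states the general theorems, and section \ref{outline} sketches the argument. In sections \ref{amplify} and \ref{sieve} we bound the mass that a Hecke eigenfunction can place on a small set. Section \ref{averaging} turns this bound into regularity of the mass density, and section \ref{conclusion} identifies the limit. Zeros are treated in section \ref{zeros}. The appendix contains an Archimedean computation.

\section{Definitions and Notation}
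\label{notation}

\subsection{Arithmetic Manifolds}
\label{manifolds}

Let $F$ be a number field with $d \ge 1$ complex places and adele ring $\A$. Let $B$ be a quaternion division algebra over $F$ which is ramified at every real place, and put $\GG = PB^\times$. Then
\begin{equation*}
G = \GG(F \otimes \R) = K_0 \times G_1 \times \cdots \times G_d,
\end{equation*}
where $G_i = PGL(2,\C)$ and $K_0$ is a product of copies of $SO(3)$. Let $K = K_0 \times PU(2)^d$. We fix a compact open subgroup $K_f$ of $\GG(\A_f)$ and set
\begin{equation*}
X = \GG(F) \backslash \GG(\A) / K_f, \qquad Y = X/K.
\end{equation*}
These spaces are compact, and we give them their invariant probability measures. For simplicity we assume that $X$ is connected, so that $X = \Gamma \backslash G$ and $Y = \Gamma \backslash (\HH^3)^d$. This holds if $F$ has narrow class number one and $K_f$ comes from a maximal order. Implied constants may depend on $X$ and on $\epsilon$, but never on the automorphic form.

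We fix a left invariant Riemannian distance on $PGL(2,\C)$. Given $T = (T_1, \ldots, T_d)$ with $T_i \ge 1$, a number $c > 0$ and a set $E \subset X$, we write
\begin{equation*}
Q = T_1 \cdots T_d, \qquad \Bb(c) = K_0 \times \prod_{i=1}^d \{ g \in G_i : \operatorname{dist}(g,1) < c/T_i \}, \qquad E[c] = E \cdot \Bb(c).
\end{equation*}
The sets $\Bb(c)$ are symmetric, and $\Bb(c)\Bb(c') \subset \Bb(c+c')$.

\subsection{Representation Theory of $PGL(2,\C)$}
\label{reps}

Let $a_s = \operatorname{diag}(e^s,1)$, $A = \{a_s\}$ and $M = \{ \operatorname{diag}(e^{it},1) \}$. Choose a basis $J_1, J_2, J_3$ of $\mathfrak{su}(2)$ with $J_3 = \tfrac12 \operatorname{diag}(i,-i)$ and $[J_1,J_2] = J_3$ cyclically. Put $N_j = -iJ_j$. These six matrices form a real basis of $\mathfrak{sl}(2,\C)$, and $a_s = \exp(sN_3)$. The centre of the enveloping algebra contains
\begin{equation*}
\Omega_1 = \sum_j (N_j^2 - J_j^2), \qquad \Omega_2 = \sum_j N_j J_j.
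\end{equation*}

Let $I(\ell,\nu)$ be unitarily induced from the character $\operatorname{diag}(z,1) \mapsto (z/|z|)^\ell |z|^{i\nu}$. Every nontrivial irreducible unitary representation is some $I(\ell,\nu)$, with either $\ell \in \Z_{\ge 0}$ and $\nu \in \R$, or $\ell = 0$ and $\nu \in i(0,1)$. On $I(\ell,\nu)$ we have
\begin{equation}
\label{casimir}
\Omega_1 = \ell^2 - \nu^2 - 1, \qquad \Omega_2 = \pm \ell\nu, \qquad (\Omega_1+1)^2 + 4\Omega_2^2 = (\ell^2+\nu^2)^2.
\end{equation}
The lowest $PU(2)$-type $V_\ell$ of $I(\ell,\nu)$ has dimension $2\ell+1$.

\subsection{Automorphic Forms}
\label{forms}

The space $L^2(X)$ is the sum of the constants and the $K_f$-fixed vectors of certain infinite dimensional automorphic representations $\sigma$, which we call its \emph{constituents}. Each has a cuspidal Jacquet--Langlands transfer to $PGL_2/F$ of bounded level.

Fix a finite set $S$ of places, containing the infinite ones, outside which $B$ is split and $K_f$ is maximal. All ideals will be prime to $S$. We normalise the Hecke operators $T_\n$ so that their eigenvalues on $\sigma$ are the coefficients of $L^S(s,\sigma) = \sum \lambda_\sigma(\n) N\n^{-s}$. Each $T_\n$ is self-adjoint, and equals $N\n^{-1/2}$ times a sum of right translations by elements of $\GG(\A_f)$. We have
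\begin{equation}
\label{hecke}
T_{\mathfrak m} T_\n = \sum_{\dd | (\mathfrak m, \n)} T_{\mathfrak m \n/\dd^2}, \qquad T_\n 1 = N\n^{-1/2} \sum_{\dd | \n} N\dd.
\end{equation}

A \emph{Hecke operator} is a finite real linear combination $D$ of the $T_\n$. We write $D(\sigma)$ and $D(1)$ for its eigenvalues on $\sigma$ and on the constants. We write $H \preceq D$ if each coefficient of $D$ is at least the absolute value of the corresponding coefficient of $H$. By (\ref{hecke}), such inequalities may be multiplied.

If a constituent $\tau$ is trivial on $K_0$ and has components $I(\ell_i,\nu_i)$ at the complex places, we put $|\tau| = \prod_i (1 + \ell_i + |\nu_i|)$. Its analytic conductor is then $O(|\tau|^4)$. The letter $\tau$ is reserved for constituents trivial on $K_0$.

A constituent $\pi$ is of \emph{cohomological type} and weight $\ell = (\ell_1, \ldots, \ell_d)$ if its component at $G_i$ is $I(\ell_i,0)$ with $\ell_i \ge 1$ for every $i$. (The weight in \cite{Ma} is $k_i = 2\ell_i$.) Its component $\pi_0$ at $K_0$ is arbitrary. Choose a copy $V$ of $\pi_0 \otimes V_{\ell_1} \otimes \cdots \otimes V_{\ell_d}$ in $\pi \cap L^2(X)$. A unit vector $\phi \in V$ which has highest weight at each complex place will be called a \emph{cohomological form}. An orthonormal basis $\phi_j$ of $V$ gives the components of a vector valued form $\Phi$. By Schur orthogonality, the normalised mass density of $\Phi$ is
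\begin{equation*}
|\Phi(y)|^2 = \frac{1}{\dim V} \sum_j |\phi_j(x)|^2 = \int_K |\phi(xu)|^2 du, \qquad y = xK.
\end{equation*}
When $d = 1$ and $\pi_0$ is trivial, this is the function $\|\omega\|^2$ of theorem \ref{intro1} with $n = \ell-1$; see \cite{BW, Ma}. More generally, for $b \in C(X)$ we define functions on $Y$ by
\begin{equation*}
m_b(y) = \int_K b(xu) |\phi(xu)|^2 du, \qquad \overline{b}(y) = \int_K b(xu) du.
\end{equation*}
In particular $m_1 = |\Phi|^2$.

\section{Statement of Results}
\label{results}

Our main result contains theorem \ref{intro1} as the case $d = 1$, $b = 1$.

\begin{theorem}
\label{main}
There is $p > 1$ with the following property. Let $\phi$ run through cohomological forms on $X$ with $\max_i \ell_i \to \infty$. Then for every $b \in C(X)$,
\begin{equation*}
\| m_b - \overline{b} \|_{L^p(Y)} \longrightarrow 0.
\end{equation*}
In particular, $|\Phi|^2 \to 1$ in $L^p(Y)$.
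\end{theorem}

It rests on two quantitative theorems. The first applies to every vector in every constituent.

\begin{theorem}
\label{small}
There is $\eta > 0$ such that the following holds for all $T$ and all measurable $E \subset X$ with $\vol(E[6]) \le Q^{-1+\eta}$. If $\psi$ is a unit vector in a constituent of $L^2(X)$, then
\begin{equation*}
\int_E |\psi|^2 dx \ll Q^{-\eta}.
\end{equation*}
\end{theorem}

For the second, fix a nonzero even function $\kappa_0 \ge 0$ in $C_0^\infty(-1,1)$. Let $S^i_r$ be the operator on $Y$ which averages in the $i$th copy of $\HH^3$ against the probability density proportional to $\kappa_0(\operatorname{dist}/r)$. Put $S_r = S^1_r \cdots S^d_r$.

\begin{theorem}
\label{regular}
There are $p > 1$ and $\delta > 0$ such that, for every cohomological form $\phi$, every $b \in C^1(X)$ and every $r \in \{1, \tfrac12, \tfrac14, \ldots\}$,
\begin{equation*}
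\| m_b \|_p \ll \|b\|_{C^1}, \qquad \| m_b - S_r m_b \|_p \ll \|b\|_{C^1} \, r^\delta.
\end{equation*}
\end{theorem}

The kernel of $S_r$ has derivatives of size $r^{-O(1)}$. Theorem \ref{regular} therefore shows that a power saving in the weak form of QUE, with polynomial dependence on the test function, would imply a power saving in total variation.

Sequences as in theorem \ref{main} are supplied by base change. For example, let $F$ be imaginary quadratic of class number one, let $q$ be a split prime, and let $B$ be ramified at the two primes above $q$. Every holomorphic newform on $\Gamma_0(q)$ then gives a cohomological form on the space $X$ attached to a maximal order.

\subsection{Equidistribution of Zero Currents}

Suppose that $\pi_0$ is trivial. The space $X/K_0M^d$ is a bundle over $Y$. Away from a null set, its fibre $\Sigma_y \simeq (\C P^1)^d$ is the product of the unit tangent spheres at $y$. Since $\phi$ has highest weight, $u \mapsto \phi(xu)$ is a polynomial of degree $2\ell_i$ in the first column of $u_i \in SU(2)$. It therefore defines a holomorphic section of $\mathcal O(2\ell_1, \ldots, 2\ell_d)$ on $\Sigma_y$. This section is nonzero for almost every $y$, because $\phi$ is real analytic. Let $Z_y$ be its zero divisor, and let $\omega_i$ be the invariant area form of total mass one on the $i$th sphere.

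\begin{theorem}
\label{zerothm}
Fix a weight $\ell$, and let $\phi$ run through cohomological forms of weight $N\ell$ with $\pi_0$ trivial and $N \to \infty$. Put $\omega = \sum 2\ell_i \omega_i$. For every continuous family $\xi = (\xi_y)$ of $(d-1,d-1)$-forms on the fibres,
\begin{equation*}
\int_Y \left| \frac1N \int_{Z_y} \xi_y - \int_{\Sigma_y} \omega \wedge \xi_y \right| dy \longrightarrow 0.
\end{equation*}
\end{theorem}

\section{Outline of the Proof}
\label{outline}

Take $d = 1$. To prove theorem \ref{regular} we must show that $|\Phi|^2$ has small correlation with every bounded function $h$ on $Y$ of frequency $T$. The vector $\phi$ moves with bounded speed under the geodesic flow, whatever its weight. We may therefore replace $h$ by its average along short geodesic segments. This average is small outside a subset of $X$ of volume roughly $T^{-1}$, as in the velocity averaging lemmas of kinetic theory \cite{GLPS}; compare also \cite{LL}. So it is enough to show that $\phi$ has little mass on an arbitrary set of volume $T^{-1+\eta}$ which is a union of balls of radius $1/T$. This is theorem \ref{small}.

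As in the entropy bounds of Bourgain and Lindenstrauss \cite{BL} and of Silberman and Venkatesh \cite{SV}, we apply an amplifier to $1_E \phi$ and take absolute values. Those papers count Hecke returns to thin tubes by Diophantine arguments. Our set has no structure, and we count returns spectrally. If $|\lambda_\pi(\p)|$ is usually of size one, the count involves central values $L(1/2,\tau)$ with $|\tau|$ at most about $T$. The convex bound for these is $T$, which exactly cancels the volume $T^{-1}$. Subconvexity then gives a saving.

We cannot exclude that $\lambda_\pi(\p)$ is close to zero at nearly all the relevant primes. The usual remedy \cite{IS} is to amplify with $T_{\p^2}$, but this amplifier is too sparse for the preceding argument. We use it instead to pass the problem from $\pi$ to other representations. Let $x(\tau)$ be the mean of $\lambda_\tau(\p^2)$. The squared amplifier has eigenvalue $x^2$. We are free to add any Hecke operator with nonnegative coefficients, and we replace $x^2$ by
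\begin{equation*}
x^2(1+x).
\end{equation*}
By the large sieve, the factor $x^2$ is small for all but very few $\tau$. The factor $1+x$ is the mean of $\lambda_\tau(\p)^2$, so it is small for the $\tau$ which have the same defect as $\pi$. The few that remain have good amplifiers, and the first argument applies to each of them.

This is where compactness matters. A typical Eisenstein series has $x$ close to $1$, and there are too many of them to treat one at a time.

\section{Amplification and Positivity}
\label{amplify}

In this section and the next we fix $T$, and we may assume that $Q$ is large. For a constituent $\sigma$ and a measurable set $E$, define
\begin{equation*}
\beta(\sigma,E) = \sup \left\{ \int_E |\psi|^2 dx : \psi \in \sigma \cap L^2(X), \ \|\psi\|_2 = 1 \right\}.
\end{equation*}
We write $W_\tau$ for the projection of $W \in L^2(X)$ to $\tau$.

\subsection{A Positive Majorant}

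\begin{lemma}
\label{majorant}
Let $\sigma$ be a constituent and let $E \subset X$ be measurable. Let $H$ and $D$ be Hecke operators with $H^2 \preceq D$ and $D(1) \ll Q^3$. There is a $K_0$-invariant function $W$ which vanishes outside $E[3]$ and satisfies $\|W\|_2 \ll 1$, such that
\begin{equation*}
H(\sigma)^2 \beta(\sigma,E) \ll D(1) \vol(E[3]) + \sum_{|\tau| \le Q^{1+\epsilon}} |D(\tau)| \, \|W_\tau\|_2^2 + 1.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $\beta(\sigma,E) > 0$. Choose a unit vector $\psi \in \sigma$ with $\mu = \int_E |\psi|^2 \ge \beta(\sigma,E)/2$, and let $\chi = \mu^{-1/2} 1_E \psi$. Then $\|\chi\|_2 = 1$ and $\langle \chi, \psi \rangle = \mu^{1/2}$, so
\begin{equation}
\label{amp}
H(\sigma)^2 \mu = |\langle H\chi, \psi \rangle|^2 \le \langle H^2 \chi, \chi \rangle \le \langle D|\chi|, |\chi| \rangle.
\end{equation}

We now replace $|\chi|$ by a function whose frequency is bounded in terms of $T$ alone. For $c = 1, 2$ put
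\begin{equation*}
w_c(x) = \left( \frac{1}{\vol \Bb(c)} \int_{\Bb(c)} |\chi(xg)|^2 dg \right)^{1/2},
\end{equation*}
so that $\|w_c\|_2 = 1$. An element $u \in \GG(\A_f)$ commutes with $G$. If we translate by $g \in \Bb(1)$, average over $g$ and apply Cauchy--Schwarz, we obtain
\begin{equation*}
\int |\chi(x)| |\chi(xu)| dx \le \int w_1(x) w_1(xu) dx,
\end{equation*}
where the integrals are over $\GG(F) \backslash \GG(\A)$. Hence $\langle D|\chi|, |\chi| \rangle \le \langle Dw_1, w_1 \rangle$.

For $g \in \Bb(1)$ we have $x\Bb(1) \subset xg\Bb(2)$, and so $w_1(x) \le C w_2(xg)$ for a constant $C$. Let $\kappa$ be a smooth $K_0$-invariant probability density supported in $\Bb(1)$, whose derivatives of order $j$ in the factor $G_i$ have $L^1$ norm $O_j(T_i^j)$. Define
\begin{equation*}
W(x) = C \int_G \kappa(g) w_2(xg) dg.
\end{equation*}
Then $W$ is $K_0$-invariant, vanishes outside $E[3]$, and satisfies $\|W\|_2 \le C$. Also $W \ge w_1$, so (\ref{amp}) gives $H(\sigma)^2 \mu \le \langle DW, W \rangle$.

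We expand this inner product spectrally. The constants contribute $D(1) \langle W, 1 \rangle^2 \ll D(1) \vol(E[3])$. Let $\Omega$ be the fourth order operator in (\ref{casimir}), acting through $G_i$. Then $\|\Omega^j W\|_2 \ll_j T_i^{4j}$ for all $j$. The projection of $W$ to the $\tau$ with $1 + \ell_i + |\nu_i| > T_i Q^{\epsilon/d}$ therefore has norm $O(Q^{-2})$. Since $D$ has nonnegative coefficients, its operator norm is $D(1) \ll Q^3$. So the $\tau$ with $|\tau| > Q^{1+\epsilon}$ contribute $O(1)$.
\end{proof}

\subsection{Constituents with Large Hecke Eigenvalues}

Michel and Venkatesh \cite{MV} prove that $L(1/2,\Pi) \ll_F C(\Pi)^{1/4-\delta_0}$ for every unitary cuspidal representation $\Pi$ of $GL_2/F$, where $C(\Pi)$ is the analytic conductor and $\delta_0 > 0$ is absolute. We apply this to $\tau \otimes |\cdot|^{it}$ and remove the Euler factors at $S$. This gives $0 < \theta < 1$ such that
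\begin{equation}
\label{subconvex}
L^S(\tfrac12 + it, \tau) \ll |\tau|^{1-\theta} (1+|t|)^{O(1)}.
\end{equation}
We fix the parameters
\begin{equation*}
L = Q^{1-\theta/2}, \qquad P = L^{1/4}, \qquad \gamma = \theta/16,
\end{equation*}
so that $Q^{1/8} \le P \le Q^{1/4}$.

Let $F_S$ be the compositum of the finitely many quadratic extensions of $F$ which are unramified outside $S$. By Chebotarev's theorem there is a set $\Pp$ of primes with $P < N\p \le 2P$, of cardinality $R \asymp P/\log P$, which contains equally many primes in each Frobenius class of $F_S/F$. Every nontrivial quadratic character unramified outside $S$ then sums to zero over $\Pp$. We call a constituent $\sigma$ \emph{large} if
\begin{equation*}
\sum_{\p \in \Pp} |\lambda_\sigma(\p)| \ge P^{1-\gamma}.
\end{equation*}

\begin{prop}
\label{large}
If $\sigma$ is large and $\vol(E[3]) \le Q^{-1+\theta/8}$, then $\beta(\sigma,E) \ll Q^{-\theta/4}$.
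\end{prop}

\begin{proof}
Take
\begin{equation*}
H = \Big( \sum_{\p \in \Pp} \operatorname{sgn}(\lambda_\sigma(\p)) T_\p \Big)^4.
\end{equation*}
Then $H(\sigma) \ge L^{1-\gamma}$ and $H^2 \preceq (\sum_{\Pp} T_\p)^8$. By (\ref{hecke}), a product $T_{\p_1} \cdots T_{\p_8}$ contains $T_\n$ with bounded coefficient, and contains it only if $\p_1 \cdots \p_8 = \n\dd^2$ for some $\dd$. If $\n$ has $2j$ prime factors, the number of such $8$-tuples is $O(P^{4-j}) = O(L N\n^{-1/2})$.

Fix $v \ge 0$ in $C_0^\infty(0,\infty)$ with $v \ge 1$ on $[1,2]$. For a suitable constant $C$ we then have $H^2 \preceq D$, where
\begin{equation*}
D = CL \sum_{z} \sum_\n \frac{v(N\n/z)}{N\n^{1/2}} T_\n
\end{equation*}
and $z$ runs over the powers of $2$ in $[1, 2^8L^2]$. By (\ref{hecke}), $D(1) \ll L^3$. Let $\widetilde v$ be the Mellin transform of $v$. Since $L^S(s,\tau)$ is entire, (\ref{subconvex}) gives
\begin{equation*}
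\sum_\n \frac{v(N\n/z) \lambda_\tau(\n)}{N\n^{1/2}} = \frac{1}{2\pi} \int_\R L^S(\tfrac12+it,\tau) \widetilde v(it) z^{it} dt \ll |\tau|^{1-\theta}.
\end{equation*}
Hence $D(\tau) \ll L Q^{1-\theta+2\epsilon}$ for $|\tau| \le Q^{1+\epsilon}$. Lemma \ref{majorant} now yields
\begin{equation*}
\beta(\sigma,E) \ll L^{2\gamma} \left( L \vol(E[3]) + \frac{Q^{1-\theta+2\epsilon}}{L} \right) \ll Q^{\theta/8} \left( Q^{-3\theta/8} + Q^{-\theta/2+2\epsilon} \right) \ll Q^{-\theta/4}. \qedhere
\end{equation*}
\end{proof}

\section{Application of the Large Sieve}
\label{sieve}

\subsection{Counting Exceptional Constituents}

We need two estimates for cuspidal representations $\Pi$ of $GL_2/F$ or $GL_3/F$ with central character of finite order. The first is the Rankin--Selberg bound \cite{Br}
\begin{equation}
\label{RSbound}
\sum_{N\n \le z} |\lambda_\Pi(\n)|^2 \ll C(\Pi)^\epsilon z^{1+\epsilon}.
\end{equation}
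The second is the large sieve of Duke and Kowalski \cite{DK}, in the unconditional form due to Thorner and Zaman \cite{TZ}. There is a constant $c$ such that, if $\Ff$ is a set of such representations of one of these groups, all with $C(\Pi) \le C_0$, then
\begin{equation}
\label{LS}
\sum_{\Pi \in \Ff} \Big| \sum_{N\n \le z} c_\n \lambda_\Pi(\n) \Big|^2 \ll (C_0 z)^\epsilon (z + C_0^c |\Ff|) \sum_{N\n \le z} |c_\n|^2
\end{equation}
for all complex numbers $c_\n$.

Define the real number
\begin{equation*}
x(\tau) = \frac1R \sum_{\p \in \Pp} \lambda_\tau(\p^2), \qquad \text{so that} \qquad 1 + x(\tau) = \frac1R \sum_{\p \in \Pp} \lambda_\tau(\p)^2 \ge 0.
\end{equation*}

\begin{lemma}
\label{count}
There is an integer $n$, independent of $T$, such that the constituents with $|\tau| \le Q^2$ have the following properties.
\begin{enumerate}
\item[(i)] We have $\sum_{\p \in \Pp} \lambda_\tau(\p)^4 \ll P^{1+\epsilon}$, and hence $x(\tau) \ll P^\epsilon$.
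\item[(ii)] For fixed $0 < \kappa < 1/4$, the number of them with $|x(\tau)| > P^{-\kappa}$ is $O(P^{2n\kappa+\epsilon})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Weyl's law on $X$ there are $Q^{O(1)}$ constituents with $|\tau| \le Q^2$. We have $\lambda_\tau(\p^2) = \lambda_{\Ad\tau}(\p)$, where $\Ad\tau$ is the Gelbart--Jacquet lift \cite{GJ}. This lift is of one of three kinds: a cuspidal representation $\Pi$ of $GL_3$, a sum $\chi \boxplus \Pi$ with $\Pi$ cuspidal on $GL_2$, or a sum of three characters. The characters which occur are nontrivial, quadratic and unramified outside $S$.

By \cite{Ram}, $\Ad\tau$ determines $\tau$ up to a twist. The twisting character must be quadratic and unramified outside $S$, so there are $O(1)$ possibilities for it. It follows that only $O(1)$ constituents are of the third kind. They satisfy $|\lambda_\tau(\p)| \le 2$, and we may ignore them. For the others, the map $\tau \mapsto \Pi$ has bounded fibres, $C(\Pi) \le Q^{O(1)}$, and $\lambda_\tau(\p)^2 = \lambda_\Pi(\p) + O(1)$. Part (i) follows from (\ref{RSbound}).

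For (ii), put $s_j = \sum_{\Pp} \lambda_\Pi(\p)^j$. Our choice of $\Pp$ gives $s_1 = Rx(\tau)$. For $j \ge 2$, (\ref{RSbound}) gives
\begin{equation*}
|s_j| \le \Big( \sum_{\Pp} |\lambda_\Pi(\p)|^2 \Big)^{j/2} \ll P^{j/2+\epsilon}.
\end{equation*}
Let $e_n$ be the sum of $\lambda_\Pi(\n)$ over the products $\n$ of $n$ distinct primes of $\Pp$. By Newton's identities, $n! \, e_n - s_1^n$ is a fixed linear combination of monomials $s_{j_1} s_{j_2} \cdots$ with $j_1 + j_2 + \cdots = n$ and some $j_i \ge 2$. If $|x(\tau)| > P^{-\kappa}$, each of these is $o(|s_1|^n)$, and so $|e_n| \gg P^{n(1-\kappa)-\epsilon}$.

Since $P \ge Q^{1/8}$, we may fix $n$ so large that the term $z = (2P)^n$ dominates in (\ref{LS}). Then $\sum_\Pi |e_n|^2 \ll P^{2n+\epsilon}$, and (ii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{small}}

Let $\sigma$ be a constituent, and suppose that $\vol(E[6]) \le Q^{-1+\theta/8}$. It suffices to bound $\beta(\sigma,E)$ by a fixed negative power of $Q$. If $\sigma$ is large, this is proposition \ref{large}.

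If $\sigma$ is not large, at most $2P^{1-\gamma} \le R/2$ primes of $\Pp$ have $|\lambda_\sigma(\p)| > 1/2$. Let $\Pp'$ consist of the others, so that $\lambda_\sigma(\p^2) \le -3/4$ for $\p \in \Pp'$. Put
\begin{equation*}
H = \frac1R \sum_{\p \in \Pp'} T_{\p^2}, \qquad U = \frac1R \sum_{\p \in \Pp} T_{\p^2}, \qquad D = U^2 + U^3.
\end{equation*}
Then $|H(\sigma)| \ge 3/8$, $H^2 \preceq D$ and $D(1) \ll P^3$. Lemma \ref{majorant} gives
\begin{equation}
\label{cubic}
\beta(\sigma,E) \ll P^3 \vol(E[3]) + \sum_{|\tau| \le Q^2} x(\tau)^2 (1 + x(\tau)) \|W_\tau\|_2^2 + R^{-2}.
\end{equation}
(To obtain the last term, we apply the lemma to $RH$ and $R^2D$, and divide by $R^2$.) The first term is at most $Q^{-1/8}$. Let $\kappa = \theta/16n$. We split the sum into three parts, using $\sum_\tau \|W_\tau\|_2^2 \ll 1$ in the first two.

The $\tau$ with $|x(\tau)| \le P^{-\kappa}$ contribute $O(P^{-2\kappa})$.

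If $\tau$ is not large, H\"older's inequality and lemma \ref{count}(i) give
\begin{equation*}
1 + x(\tau) \le \frac1R \Big( \sum_{\Pp} |\lambda_\tau(\p)| \Big)^{2/3} \Big( \sum_{\Pp} \lambda_\tau(\p)^4 \Big)^{1/3} \ll P^{-\gamma/2}.
\end{equation*}
In particular $x(\tau)$ is bounded, and these $\tau$ contribute $O(P^{-\gamma/2})$.

The remaining $\tau$ are large, and by lemma \ref{count}(ii) there are $O(P^{\theta/8+\epsilon})$ of them. Since $W$ vanishes outside $E[3]$, Cauchy--Schwarz gives
\begin{equation*}
\|W_\tau\|_2^2 = \sup_{\psi \in \tau, \ \|\psi\|_2 = 1} |\langle W, \psi \rangle|^2 \ll \beta(\tau, E[3]).
\end{equation*}
Proposition \ref{large} applies to the set $E[3]$, because $E[3][3] \subset E[6]$. These $\tau$ therefore contribute $O(P^{\theta/8+\epsilon} Q^{-\theta/4}) = O(Q^{-\theta/5})$.

Every term of (\ref{cubic}) is thus bounded by a fixed negative power of $Q$, and theorem \ref{small} holds for any small enough $\eta$. No bound on the conductor of $\sigma$ has been used. \qed

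\section{Proof of Theorem \ref{regular}}
\label{averaging}

For $s \in \R^d$ write $a_s = (a_{s_1}, \ldots, a_{s_d}) \in G$. The only Archimedean property of $\phi$ needed here is
\begin{equation}
\label{slow}
\| \phi(\,\cdot\, a_s) - \phi \|_2 \le 2 \sum_i |s_i|,
\end{equation}
which follows from lemma \ref{arch} in the appendix. We assume that $\|b\|_{C^1} \le 1$.

Put $\Delta^i_1 = S^i_1$, and $\Delta^i_r = S^i_r - S^i_{2r}$ for $r = \tfrac12, \tfrac14, \ldots$. For a $d$-tuple $\mathbf r$ of such radii, put
\begin{equation*}
\Delta_{\mathbf r} = \Delta^1_{r_1} \cdots \Delta^d_{r_d}, \qquad \rho = r_1 \cdots r_d.
\end{equation*}
These operators are self-adjoint.

\begin{prop}
\label{LP}
Let $\alpha = \eta/(3d+4)$. Then $\| \Delta_{\mathbf r} m_b \|_1 \ll \rho^\alpha$.
\end{prop}

\begin{proof}
We may assume that $\rho$ is small. By duality it suffices to bound $\int_Y h m_b$, where $h = \Delta_{\mathbf r} f$ and $\|f\|_\infty \le 1$. The function $h$ is bounded, and its gradient in the $i$th variable is $O(1/r_i)$. We regard $h$ as a function on $X$. Put $s_0 = \rho^\alpha$ and
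\begin{equation*}
g(x) = s_0^{-d} \int_{[0,s_0]^d} h(xa_s) ds.
\end{equation*}
By (\ref{slow}), translation by $a_{-s}$ changes $b|\phi|^2$ by $O(s_0)$ in $L^1(X)$ when $s \in [0,s_0]^d$. Therefore
\begin{equation}
\label{flow}
\int_Y h m_b \, dy = \int_X h b |\phi|^2 dx = \int_X g b |\phi|^2 dx + O(s_0).
\end{equation}

We next bound $\|g\|_2$. The spherical function of $\HH^3$ with Laplace eigenvalue $\lambda = 1+t^2 \ge 0$ is
\begin{equation*}
\varphi_\lambda(s) = \frac{\sin ts}{t \sinh s}.
\end{equation*}
It satisfies $|\varphi_\lambda| \le 1$ and $|1 - \varphi_\lambda(s)| \le \lambda s^2$. So $\Delta^i_r$ acts on a $\lambda$-eigenfunction of the $i$th Laplacian by a scalar $c_r(\lambda)$, where $|c_1(\lambda)| \le 1$, and $c_r(\lambda) \ll \min(1, r^2\lambda)$ for $r < 1$. Decompose $f = \sum f_{\boldsymbol\lambda}$ into joint eigenfunctions of the $d$ Laplacians. Then
\begin{equation*}
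\|g\|_2^2 = \sum_{\boldsymbol\lambda} \|f_{\boldsymbol\lambda}\|_2^2 \prod_{i=1}^d \left( c_{r_i}(\lambda_i)^2 \, s_0^{-2} \int_0^{s_0} \!\! \int_0^{s_0} \varphi_{\lambda_i}(s-s') \, ds \, ds' \right).
\end{equation*}
For $\lambda \ge 2$ we have $|\varphi_\lambda(s)| \le \min(1, 1/|ts|)$, so the double average is $O(\lambda^{-1/2} s_0^{-1} \log \lambda)$. The $i$th factor is then $O(r_i s_0^{-1} \log(2/r_i))$. For $\lambda_i < 2$ it is $O(r_i^4)$, which is smaller. Hence
\begin{equation}
\label{gL2}
\|g\|_2^2 \ll \rho^{1-(d+1)\alpha}.
\end{equation}

We apply theorem \ref{small} with
\begin{equation*}
E = \{ x : |g(x)| \ge \rho^\alpha \}, \qquad T_i = r_i^{-1} \rho^{-2\alpha}, \qquad Q = \rho^{-1-2d\alpha}.
\end{equation*}
The first derivatives of $g$ along $G_i$ are $O(1/r_i)$, and $g$ is $K_0$-invariant. So translation by an element of $\Bb(6)$ changes $g$ by $O(\rho^{2\alpha})$, and $|g| \ge \rho^\alpha/2$ on $E[6]$. By (\ref{gL2}),
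\begin{equation*}
\vol(E[6]) \ll \rho^{1-(d+3)\alpha}.
\end{equation*}
Our choice of $\alpha$ gives $1 - (d+3)\alpha > (1+2d\alpha)(1-\eta)$. Thus $\vol(E[6]) \le Q^{-1+\eta}$ once $\rho$ is small, and
\begin{equation*}
\int_X |g| |\phi|^2 dx \ll \rho^\alpha + \int_E |\phi|^2 dx \ll \rho^\alpha + Q^{-\eta} \ll \rho^\alpha.
\end{equation*}
Together with (\ref{flow}), this proves the proposition.
\end{proof}

The kernel of $\Delta_{\mathbf r}$ on $Y$ is $O(\rho^{-3})$, and $\|m_b\|_1 \le 1$. Hence $\|\Delta_{\mathbf r} m_b\|_\infty \ll \rho^{-3}$. Take $p = 1 + \alpha/4$ and $\delta = \alpha/4p$. Interpolating with proposition \ref{LP}, we obtain
\begin{equation*}
\| \Delta_{\mathbf r} m_b \|_p \ll \rho^{(\alpha - 3(p-1))/p} = \rho^\delta.
\end{equation*}
The continuous function $m_b$ is the sum of $\Delta_{\mathbf r} m_b$ over all $\mathbf r$. Likewise $m_b - S_r m_b$ is the sum over those $\mathbf r$ with $\min_i r_i < r$. Summing the geometric series gives both bounds of theorem \ref{regular}. \qed

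\section{Conclusion of Proof}
\label{conclusion}

It remains to identify the weak limits. This follows the strategy of \cite{Li}, which was carried out over number fields in \cite{SS}, and we claim no novelty for the next statement. We include a proof because theorems \ref{small} and \ref{regular} make it short. In particular, they immediately exclude concentration on totally geodesic submanifolds, which is the main difficulty in \cite{SS}.

\begin{prop}
\label{weak}
If $\max_i \ell_i \to \infty$, the measures $|\phi|^2 dx$ tend weakly to $dx$ on $X$.
\end{prop}

We use the following case of a theorem of Einsiedler and Lindenstrauss \cite{EL}. Let $G'$ be a finite product of real and $p$-adic algebraic groups, and let $\Lambda$ be a lattice in $G_1 \times G'$. Let $\mu$ be a probability measure on $\Lambda \backslash (G_1 \times G')$ which is invariant under $A \subset G_1$. Suppose that
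\begin{enumerate}
\item[(a)] $\mu$ is $G'$-recurrent;
\item[(b)] almost every $A$-ergodic component of $\mu$ has positive entropy;
\item[(c)] almost every point has finite stabiliser in $M \times G'$.
\end{enumerate}
Then $\mu$ is an average of homogeneous measures, each invariant under a connected semisimple subgroup of $G_1$ of real rank one. Such a subgroup is either $G_1$ or a conjugate of $PSL(2,\R)$.

\begin{proof}[Proof of proposition \ref{weak}]
Let $\mu$ be a weak limit. After passing to a subsequence and relabelling, we may assume that $\ell_1 \to \infty$. By lemma \ref{arch}, $\mu$ is invariant under $A \subset G_1$. By theorem \ref{regular}, the densities $|\Phi|^2$ are bounded in $L^p$ with $p > 1$. Hence the image of $\mu$ on $Y$ is absolutely continuous.

Fix $\p \notin S$, and let $G' = K_0 \times G_2 \times \cdots \times G_d \times PGL(2,F_\p)$. Then $X$ is the quotient of a space $\Lambda \backslash (G_1 \times G')$, with $\Lambda \subset \GG(F)$, by the maximal compact subgroup at $\p$. We lift $\mu$ to a measure invariant under that subgroup, and check the three conditions.

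Condition (a) holds for any limit of eigenfunctions of $T_\p$. This is \cite[\S 8]{Li}, whose proof uses only the eigenvalue equation on the tree.

For (b), take $T = (T_1, 1, \ldots, 1)$ and $E = (x\mathcal C)[1]$, where $\mathcal C$ is a fixed compact subset of the centraliser of $A$ in $G$. Then $E$ is open and $\vol(E[6]) \ll T_1^{-4}$. Theorem \ref{small} gives $\mu(E) \ll T_1^{-\eta}$, uniformly in $x$. The measures of Bowen balls for $A$ therefore decay at a uniform exponential rate, which implies (b) as in \cite{BL, Li}.

For (c), suppose that the point represented by $(g_1,g')$ has nontrivial stabiliser in $M \times G'$. Then a nontrivial element of $\GG(F)$ fixes the point of $\HH^3$ determined by $g_1$. This confines that point to a countable union of geodesics, which is a null condition by absolute continuity.

We may therefore write $\mu$ as an average of measures $\nu$ on $X$, each invariant under a three dimensional Lie subalgebra $\mathfrak l$ of $\mathfrak g_1 = \operatorname{Lie}(G_1)$. We may also assume that $\mathfrak l$ is normalised by $A$. Indeed, translating the decomposition by $a_s$ does not change $\mu$, and $\Ad(a_{-s})\mathfrak l$ converges in the Grassmannian to an $A$-stable subalgebra as $s \to \infty$. So we may pass to a weak limit of the distributions of the pairs $(\nu, \mathfrak l)$.

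An $A$-stable subalgebra is the sum of its intersections with $\operatorname{Lie}(MA)$ and the two root spaces, each of which has real dimension two. If it meets a root space in a line, its intersection with $\operatorname{Lie}(MA)$ preserves that line, and so lies in $\operatorname{Lie}(A)$. Thus $\mathfrak l$ either contains a root space, or is the Lie algebra of a conjugate $L_1$ of $PSL(2,\R)$ which contains $A$.

By strong approximation $\Gamma G_1$ is dense in $G$, so $dx$ is the only $G_1$-invariant probability measure on $X$, and $A$ is mixing. If $\mathfrak l$ contains a root space, then $\nu = dx$ by the unique ergodicity of horospherical actions on compact quotients \cite{Bo}.

In the other case we use Ratner's theorem \cite{Rat}. Each $L_1$-ergodic component of $\nu$ is the invariant measure on a closed orbit $\Gamma g L'$, where $L' \supset L_1$ is connected and $gL'g^{-1}$ belongs to a countable family of subgroups. Since $\mathfrak l$ is maximal in $\mathfrak g_1$, the projection of $L'$ to $G_1$ is $G_1$ or $L_1$. If it is $G_1$, then $L' \cap G_1$ is normal in $G_1$ and contains $L_1$. So $L' \supset G_1$, and the component is $dx$. If it is $L_1$, the orbit lies over points of $Y$ whose first coordinate is on one of countably many planes in $\HH^3$. These points form a null set, so such components have total weight zero. Hence $\mu = dx$.
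\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We have $|m_b| \le \|b\|_\infty m_1$ and $\|m_1\|_p \ll 1$, so we may assume that $b \in C^1(X)$. For fixed $r$, proposition \ref{weak} shows that $S_r m_b \to S_r \overline b$ pointwise and boundedly, and hence in $L^p$. By theorem \ref{regular},
\begin{equation*}
\limsup \| m_b - \overline b \|_p \ll \|b\|_{C^1} r^\delta + \| S_r \overline b - \overline b \|_p.
\end{equation*}
The right hand side tends to zero with $r$.
\end{proof}

\section{Equidistribution of Zero Currents}
\label{zeros}

We use a lemma of Shiffman and Zelditch \cite[Lemma 1.4]{SZ}, which goes back to Nonnenmacher and Voros \cite{NV}. Let $\mathcal L$ be a positive Hermitian line bundle with Chern form $\omega$ on a compact complex manifold, and let $s_N$ be holomorphic sections of $\mathcal L^N$. If $|s_N|^2$ tends weakly to a positive constant, then $N^{-1}$ times the zero divisor of $s_N$ tends weakly to $\omega$.

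\begin{proof}[Proof of theorem \ref{zerothm}]
It is enough to show that every subsequence has a further subsequence along which the conclusion holds. Choose a countable dense subset of $C(X)$ which contains $1$. By theorem \ref{main} and a diagonal argument, we may pass to a subsequence such that, for almost every $y$, we have $m_b(y) \to \overline b(y)$ for all $b$ in this subset.

For such a $y$, the squared norm of the section defined by $\phi$ on $\Sigma_y$ tends weakly to $1$. The lemma, applied to $\mathcal L = \mathcal O(2\ell_1, \ldots, 2\ell_d)$, shows that $N^{-1} Z_y \to \omega$. So the integrand in theorem \ref{zerothm} tends to zero almost everywhere. It is bounded, because the mass of $N^{-1}Z_y$ is determined by its cohomology class. The theorem follows by dominated convergence.
\end{proof}

\section{Appendix}
\label{appendix}

We prove here the two properties of highest weight vectors used above. The second is the usual Casimir argument for the invariance of a microlocal lift.

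\begin{lemma}
\label{arch}
Let $\phi$ be a cohomological form. Let $J_j$ and $N_j$ act through a factor $G_i$, and write $\ell = \ell_i$. Then $\|N_3 \phi\|_2 \le 2$, and for $b \in C^\infty(X)$ we have
\begin{equation*}
\int_X (N_3 b) |\phi|^2 dx \ll_b \ell^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
The operators $J_j$ and $N_j$ are skew-adjoint. On the space $V$ of section \ref{forms} we have $-\sum J_j^2 = \ell(\ell+1)$, and (\ref{casimir}) gives $\Omega_1 = \ell^2-1$ and $\Omega_2 = 0$. Hence
\begin{equation}
\label{Nnorm}
\sum_j \|N_j v\|_2^2 = (\ell+1) \|v\|_2^2 \qquad \text{for all } v \in V.
\end{equation}
Since $J_3 \phi = i\ell\phi$, we also have
\begin{equation}
\label{Jnorm}
\|J_1\phi\|_2^2 + \|J_2\phi\|_2^2 = \ell.
\end{equation}
The equation $\Omega_2 \phi = 0$ reads $i\ell N_3\phi = -N_1J_1\phi - N_2J_2\phi$. Both $J_1\phi$ and $J_2\phi$ lie in $V$, so (\ref{Nnorm}) and (\ref{Jnorm}) give
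\begin{equation*}
\ell \|N_3\phi\|_2 \le \sqrt{\ell+1} \sqrt{2\ell} \le 2\ell.
\end{equation*}

For the second claim, note that $\Omega_2$ is formally self-adjoint and annihilates $\phi$. Therefore
\begin{equation*}
0 = \langle \Omega_2(b\phi), \phi \rangle = \sum_j \big\langle (N_jb) J_j\phi + (J_jb) N_j\phi + (N_jJ_jb)\phi, \ \phi \big\rangle.
\end{equation*}
The term containing $J_3\phi$ equals $i\ell \int (N_3b)|\phi|^2$. By (\ref{Nnorm}) and (\ref{Jnorm}), every other term is $O_b(\ell^{1/2})$.
\end{proof}

\end{document}
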